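\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\hl}{\hat{\ell}}
\title{Minimax regret of multi-armed bandits against a more informed adversary.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the adversarial bandit problem with $K$ arms, $T$ stages and losses in $[0,1]$, in which the adversary observes the past actions of the learner. The minimax expected regret was known to lie between the orders $\sqrt{KT}$ and $\sqrt{KT\ln K}$. We prove that the logarithm is necessary. We also give an equivalent of this regret as $K\to\infty$, uniformly in $T\geq K$, which reduces to $\sqrt{KT\ln K/2}$ for long horizons. We then show that the minimax pseudo-regret lies between $\sqrt{KT}-\sqrt T-3K$ and $\sqrt{KT}$, so that its optimal constant is $1$. Both lower bounds treat the adversary as the more informed player of a game with incomplete information, who controls the beliefs of his opponent.
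\end{abstract}

\section{Introduction.}

This paper determines the asymptotic minimax regret of the adversarial multi-armed bandit problem when the adversary is adaptive, meaning that he may react to the past actions of the learner.

The model is due to Auer, Cesa-Bianchi, Freund and Schapire \cite{ACFS}. For $K$ arms and $T$ stages, they obtained an upper bound of order $\sqrt{KT\ln K}$ and a lower bound of order $\sqrt{KT}$. Two criteria are in use. The \emph{expected regret} compares the learner with the arm which turns out to be the best, and the \emph{pseudo-regret} compares him with the arm which is the best in expectation. Audibert and Bubeck \cite{AB09,AB10} removed the logarithm for the pseudo-regret, and hence for the expected regret against oblivious adversaries, who fix all the losses in advance. For the expected regret against adaptive adversaries their bound is still of order $\sqrt{KT\ln K}$, and they left open whether this can be improved (see also Section 3.4 in Bubeck-Cesa-Bianchi \cite{BCB}). The closest lower bound we know of is that of Gerchinovitz-Lattimore \cite{GL}, on the regret which an oblivious adversary can force with a small probability.

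For the pseudo-regret, the remaining question is the constant. To our knowledge, the best upper bound is $\sqrt{2KT}$. It was proved for oblivious adversaries by Lattimore-Szepesv\'ari \cite{LS}, and it is attained up to a term $O(K)$ by an algorithm of Zimmert-Lattimore \cite{ZL}. The usual argument for the lower bound gives $\frac14\sqrt{KT}$ in the limit. By contrast, when the learner observes all the losses, the sharp asymptotic expression $\sqrt{T\ln K/2}$ is classical (see \cite{CBL}).

We approach both questions through the theory of games with incomplete information. Gensbittel \cite{G}, following Aumann-Maschler \cite{AM} and Cardaliaguet-Rainer-Rosenberg-Vieille \cite{CRRV}, studies a game in which one player receives noisy signals on a hidden state, while the other sees both the state and these signals. The second player can compute the beliefs of the first. His problem therefore reduces to the choice of a process of beliefs, and its value is identified by dynamic programming and comparison. An adaptive adversary is a more informed player in this sense, since he knows everything that the learner has observed. An oblivious adversary is not. In \cite{G}, the variation of the beliefs only bounds an error term. Here it produces the leading term, as in the games studied by Mertens-Zamir \cite{MZ} and De Meyer \cite{DM}.

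We obtain two results. The first one is an equivalent of the minimax expected regret, which shows that the factor $\sqrt{\ln K}$ cannot be removed. The adversary hides many good arms, and freezes the belief on each arm before the learner can rule it out. The second one is the optimal constant for the pseudo-regret. It follows from an explicit subsolution and an explicit supersolution of the dynamic programming equation on the space of beliefs.

\section{Main results.}

\begin{notation}
We write $[K]=\{1,\dots,K\}$ with $K\geq2$, and $\Delta(K)$ for the set of probability vectors in $\RR^K$. For $\mu,\nu\in[0,1]$, the relative entropy of the corresponding Bernoulli laws is
\[\kl(\mu,\nu)=\mu\ln\frac\mu\nu+(1-\mu)\ln\frac{1-\mu}{1-\nu}\in[0,+\infty].\]
It is jointly convex and lower semi-continuous, and it satisfies Pinsker's inequality $\kl(\mu,\nu)\geq2(\mu-\nu)^2$.
\end{notation}

Player 1 is the adversary and player 2 is the learner. At each stage $t=1,\dots,T$:
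\begin{itemize}
\item Simultaneously, player 1 chooses losses $\ell_t\in[0,1]^K$ and player 2 chooses an arm $a_t\in[K]$.
\item Player 1 observes $a_t$.
\item Player 2 observes only $\ell_t(a_t)$.
\end{itemize}
Both players have perfect recall and may randomize privately. Their strategies are denoted by $\sigma$ and $\tau$ respectively. Let $\CH_t$ be the $\sigma$-field generated by the history $(a_u,\ell_u(a_u))_{u\leq t}$ of player 2, and let $L(k)=\sum_{t=1}^T\ell_t(k)$. The minimax expected regret and the minimax pseudo-regret are
\begin{align*}
R(K,T)&:=\inf_\tau\sup_\sigma\;\EE_{\sigma,\tau}\Big[\sum_{t=1}^T\ell_t(a_t)-\min_{k}L(k)\Big],\\
\Rb(K,T)&:=\inf_\tau\sup_\sigma\;\max_k\;\EE_{\sigma,\tau}\Big[\sum_{t=1}^T\ell_t(a_t)-L(k)\Big].
\end{align*}
When $\sigma$ is restricted to fixed sequences of losses, the two definitions give the same number $R^{o}(K,T)$. Clearly $R^o\leq\Rb\leq R\leq T$.

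For $s\geq0$, define
\[G(s):=\max\{\mu-\nu\;|\;\mu,\nu\in[0,1],\ \kl(\mu,\nu)\leq s\}.\]
This function gives the optimal form of Pinsker's inequality (see \cite{V,FHT}). It is concave and nondecreasing, and Lemma \ref{lemG} shows that
\begin{equation}\label{boundsG}
\max\Big\{1-e^{-s},\ \tfrac12\sqrt{1-e^{-2s}}\Big\}\leq G(s)\leq\min\big\{1,\sqrt{s/2}\big\}.
\end{equation}
In particular $G(s)\geq\frac25\min\{1,\sqrt s\}$, and $G(s)\sim\sqrt{s/2}$ as $s\to0$.

\begin{theorem}\label{thmR}
For all $K\geq2$ and $T\geq1$,
\begin{equation}\label{upperR}
R(K,T)\leq T\,G\Big(\frac{K\ln K}{T}\Big)+8\sqrt{KT}.
\end{equation}
Moreover,
\begin{equation}\label{equivR}
\lim_{K\to\infty}\ \sup_{T\geq K}\ \left|\frac{R(K,T)}{T\,G(K\ln K/T)}-1\right|=0.
\end{equation}
\end{theorem}

\begin{corollary}
There are universal constants $c,C>0$ such that, for all $K\geq2$ and $T\geq1$,
\[c\min\{T,\sqrt{KT\ln K}\}\leq R(K,T)\leq C\min\{T,\sqrt{KT\ln K}\}.\]
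If $K\to\infty$ and $T/(K\ln K)\to\infty$, then $R(K,T)\sim\sqrt{KT\ln K/2}$.
\end{corollary}

\begin{proof}
Theorem 5.1 in \cite{ACFS} states that $R^o(K,T)\geq\frac1{20}\min\{T,\sqrt{KT}\}$. This gives the lower bound when $T<K$ or when $K$ is below a fixed constant. All the other assertions follow from Theorem \ref{thmR}, \eqref{boundsG} and $R\leq T$.
\end{proof}

The strategy of player 1 behind this result is simple. He secretly gives an advantage to a small proportion of the arms, and withdraws it from any arm which has been played slightly more than $T/K$ times. Player 2 then gains almost nothing from finding a good arm. To keep his regret small he must exhaust \emph{all} the good arms, and he lacks the time to exhaust every arm. The advantage is calibrated so that most of his posterior beliefs stay well above $1/K$. With high probability, one of the arms he leaves aside is therefore good.

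Our second result concerns the pseudo-regret.

\begin{theorem}\label{thmP}
For all $K\geq2$ and $T\geq1$,
\[\sqrt{KT}-\sqrt T-3K\ \leq\ \Rb(K,T)\ \leq\ \sqrt{KT}.\]
In particular, $\Rb(K,T)\sim\sqrt{KT}$ when $K\to\infty$ and $T/K\to\infty$.
\end{theorem}

The upper bound also applies to $R^o$. The lower bound does not, because its proof requires player 1 to know the beliefs of player 2. For oblivious adversaries we only locate the constant within a factor $2$.

\begin{proposition}\label{propO}
If $K\to\infty$ and $T/K\to\infty$, then $(\frac12-o(1))\sqrt{KT}\leq R^o(K,T)\leq\sqrt{KT}$.
\end{proposition}

Theorems \ref{thmR} and \ref{thmP} are proved in sections \ref{secR} and \ref{secP}, and Proposition \ref{propO} in the appendix.

\subsection{Extensions and open problems.}

\begin{itemize}
\item We do not determine the optimal constant for $R^o$, and we do not claim that it is equal to $1$.
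\item For fixed $K$, the limit points of $\Rb(K,T)/\sqrt T$ belong to $[\sqrt K-1,\sqrt K]$. It is natural to expect a limit described by the equation of Remark \ref{remHJ}.
\item The strategy of player 2 which gives \eqref{upperR} is explicit. The one which gives the upper bound in Theorem \ref{thmP} comes from the minmax theorem. An efficient algorithm with the same guarantee would be of interest.
\end{itemize}

\section{Proof of Theorem \ref{thmR}}\label{secR}

Throughout this section, $s:=K\ln K/T$. We will use that
\begin{equation}\label{size}
T\,G(s)\geq\tfrac25\min\{T,\sqrt{KT\ln K}\}.
\end{equation}
We prove the lower bound, then the upper bound. The second step uses Lemma \ref{lemest}, which is stated and proved in the next subsection.

\medskip\noindent
\textbf{Step 1:} We prove that for every $\delta\in(0,1/8)$ there exists $K_0$ such that, for all $T\geq K\geq K_0$,
\begin{equation}\label{lowerR}
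R(K,T)\geq(1-8\delta)\,T\,G(s)-\sqrt{T\ln K/2}.
\end{equation}

Let $N:=\lceil(1+\delta)T/K\rceil$, so that $KN\leq3T$. Let $(\mu^*,\nu^*)$ attain the maximum defining $G(\ln K/N)$, and set
\[\mu:=(1-2\delta)\mu^*+\delta,\qquad\nu:=(1-2\delta)\nu^*+\delta,\qquad\varepsilon:=\mu-\nu=(1-2\delta)\,G(\ln K/N).\]
Then $\mu,\nu\in[\delta,1-\delta]$. Since $\kl$ is convex and vanishes at $(\frac12,\frac12)$,
\begin{equation}\label{budget}
N\,\kl(\mu,\nu)\leq(1-2\delta)\ln K.
\end{equation}
If $T\geq K/\delta$, then $N\leq(1+2\delta)T/K$, and the concavity of $G$ gives $G(\ln K/N)\geq G(s)/(1+2\delta)$. Otherwise $N\leq2+1/\delta$, and \eqref{boundsG} gives $G(\ln K/N)\geq1-2\delta$ if $K_0$ is large enough. In both cases,
\begin{equation}\label{gap}
\varepsilon\geq(1-2\delta)^2G(s).
\end{equation}

\emph{The strategy of player 1.} He draws independent Bernoulli variables $\xi_1,\dots,\xi_K$ of parameter $\delta$. Arm $a$ is called \emph{good} if $\xi_a=1$, and \emph{open} at stage $t$ if it has been played fewer than $N$ times before that stage. Given $\xi$ and the past, the losses $\ell_t(a)$ are independent Bernoulli variables with means
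\[m_t(a):=\begin{cases}\nu&\text{if $a$ is good and open at stage $t$,}\\ \mu&\text{otherwise.}\end{cases}\]
Fix any strategy $\tau$ of player 2. Each arm is played at most $N$ times while it is open, so that
\begin{equation}\label{learnerloss}
\EE\Big[\sum_t\ell_t(a_t)\Big]\geq\mu T-\varepsilon N\,\EE\Big[\sum_a\xi_a\Big]\geq\mu T-3\delta\varepsilon T.
\end{equation}

\emph{The beliefs of player 2.} Put $\lambda(1)=\ln\frac\nu\mu$, $\lambda(0)=\ln\frac{1-\nu}{1-\mu}$ and
\[Z_a:=\sum_{t=1}^TI_t(a)\,\lambda(\ell_t(a)),\qquad I_t(a):=\mathbf 1\{a_t=a\text{ and $a$ is open at stage }t\}.\]
Given $\xi$, the probability of a history of player 2 is a product of two kinds of factors. Those coming from $\tau$ do not depend on $\xi$. The one coming from the observation at stage $t$ depends on $\xi$ only through $\xi_{a_t}$, because the history determines which arms are open. By Bayes' rule, the variables $\xi_a$ are therefore conditionally independent given $\CH_T$, and
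\begin{equation}\label{odds}
O_a:=\frac{\PP(\xi_a=1|\CH_T)}{\PP(\xi_a=0|\CH_T)}=\frac\delta{1-\delta}\,e^{Z_a}.
\end{equation}

We now bound the variation of these beliefs. Conditionally on $(\xi,\CH_{t-1},a_t)$, the $t$-th term of $Z_a$ has mean $-I_t(a)\kl(\mu,\nu)$ if $\xi_a=0$, and $I_t(a)\kl(\nu,\mu)\geq0$ if $\xi_a=1$. Since
\[0\leq\lambda(0)-\lambda(1)=\int_\nu^\mu\frac{dz}{z(1-z)}\leq\frac{2\varepsilon}\delta,\]
its conditional variance is at most $I_t(a)\varepsilon^2/\delta^2\leq I_t(a)\kl(\mu,\nu)/(2\delta^2)$. As $\sum_tI_t(a)\leq N$, we deduce from \eqref{budget} that
\[Z_a\geq-(1-2\delta)\ln K+M_a,\]
where $M_a$ is a sum of martingale increments with $\EE[M_a^2]\leq\ln K/(2\delta^2)$.

Say that arm $a$ is \emph{ruled out} if $Z_a<-(1-\delta)\ln K$. By Chebyshev's inequality, this has probability at most $1/(2\delta^4\ln K)$. By Markov's inequality, the probability that more than $\delta K/4$ arms are ruled out is at most $2/(\delta^5\ln K)$.

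\emph{A good arm remains open.} At most $T/N\leq K/(1+\delta)$ arms are played $N$ times or more. Hence at least $\delta K/2$ arms are open at every stage. Let $B$ be the $\CH_T$-measurable set of arms which are open at every stage and are not ruled out. We have shown that
\[\PP(|B|<\delta K/4)\leq\frac2{\delta^5\ln K}.\]
For $a\in B$, \eqref{odds} gives $O_a\geq\delta K^{\delta-1}$. On the event $\{|B|\geq\delta K/4\}$, conditional independence yields
\[\PP(\text{no arm of $B$ is good}\,|\,\CH_T)=\prod_{a\in B}\frac1{1+O_a}\leq\frac1{\sum_{a\in B}O_a}\leq\frac4{\delta^2K^\delta}.\]
Thus, if $K_0$ is large enough, with probability at least $1-\delta$ some good arm is open at every stage. It follows that
\[\EE\Big[\min_a\sum_tm_t(a)\Big]\leq\mu T-(1-\delta)\varepsilon T.\]

Finally, let $X_a=L(a)-\sum_tm_t(a)$. Hoeffding's lemma, applied stage by stage, gives $\EE[e^{\theta X_a}]\leq e^{\theta^2T/8}$ for all $\theta>0$. By Jensen's inequality,
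\[\EE[\max_aX_a]\leq\inf_{\theta>0}\Big(\frac{\ln K}\theta+\frac{\theta T}8\Big)=\sqrt{T\ln K/2}.\]
Therefore $\EE[\min_aL(a)]\leq\mu T-(1-\delta)\varepsilon T+\sqrt{T\ln K/2}$. In view of \eqref{learnerloss}, the expected regret is at least $(1-4\delta)\varepsilon T-\sqrt{T\ln K/2}$, and \eqref{lowerR} follows from \eqref{gap}.

\medskip\noindent
\textbf{Step 2:} We prove \eqref{upperR}.

If $T<2K$, then $R\leq T\leq\sqrt{2KT}$, so we assume $T\geq2K$. Player 2 will apply the square-root regularization of \cite{AB09,ABL} to optimistic estimates of the losses. Optimistic estimates appear in \cite{ACFS,AB10,Neu}, and shifted estimates in \cite{ZL}. The sharp constant comes from the particular shift chosen below.

For $x>0$, define
\begin{equation}\label{defpsi}
w(x):=\frac x{e^x-1},\qquad c(x):=\frac{1-w(x)}x,\qquad\psi(x):=w(x)-1-\ln w(x).
\end{equation}
By Lemma \ref{lemG}, there exists $x^*>0$ such that $\psi(x^*)+s\leq x^*G(s)$. Set
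\[\theta:=\frac{x^*}K,\qquad\eta:=\frac1{\sqrt{2T}},\qquad D:=\{q\in\Delta(K)\;|\;q(a)\geq2/T\text{ for all }a\}.\]
At stage $t$, player 2 draws $a_t$ according to the minimizer $q_t$ over $D$ of $J_{t-1}$, where
\[J_t(q):=\sum_{u\leq t}\langle q,\hl_u\rangle-\frac2\eta\sum_a\sqrt{q(a)}.\]
He then computes, for each arm $a$ and with $x=\theta/q_t(a)$,
\begin{equation}\label{estimate}
\hl_t(a):=c(x)+\frac{\mathbf 1\{a_t=a\}}\theta\,\ln\Big(1+x\big(\ell_t(a)-c(x)\big)\Big).
\end{equation}

Fix a strategy of player 1 and let $\Phi_t=\min_DJ_t$. The first order condition at $q_t$ gives, for all $q\in D$,
\[J_t(q)\geq\Phi_{t-1}+\sum_a\left(q(a)\hl_t(a)+\frac{\big(\sqrt{q(a)}-\sqrt{q_t(a)}\big)^2}{\eta\sqrt{q_t(a)}}\right).\]
By Lemma \ref{lemest}(i) and since $q_t(a)\geq4\eta^2$, we have $\eta\sqrt{q_t(a)}\,\hl_t(a)\geq-1/2$. Each term of the sum is thus a convex quadratic function of $\sqrt{q(a)}$. Minimizing it over $\RR$, we obtain
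\[\Phi_t-\Phi_{t-1}\geq\sum_a\frac{q_t(a)\hl_t(a)}{1+\eta\sqrt{q_t(a)}\,\hl_t(a)}\geq\langle q_t,\hl_t\rangle-2\eta\sum_aq_t(a)^{3/2}\hl_t(a)^2.\]
We take expectations and sum over $t$. Using Lemma \ref{lemest}(i) and (iii), together with $\sum_a\sqrt{q(a)}\leq\sqrt K$ on $\Delta(K)$, this gives
\begin{equation}\label{ftrl}
\EE\Big[\sum_t\ell_t(a_t)\Big]=\EE\Big[\sum_t\langle q_t,\ell_t\rangle\Big]\leq\EE[\Phi_T]+\frac{2\sqrt K}\eta+4\eta T\sqrt K+T\,\frac{\psi(x^*)}{x^*}.
\end{equation}

Let $M:=\max_a\sum_t(\hl_t(a)-\ell_t(a))$. Lemma \ref{lemest}(ii) implies $\EE[e^{\theta M}]\leq K$, hence $\EE[M]\leq\ln K/\theta=Ts/x^*$. For every $q\in D$ we have $\Phi_T\leq\langle q,L\rangle+M$. Choose the vector $q$ which gives weight $2/T$ to every arm except one minimizer of $L$. Then
\[\Phi_T\leq\min_kL(k)+2K+M.\]
Substituting in \eqref{ftrl} and using $2K\leq\sqrt{2KT}$, we conclude that
\[R(K,T)\leq T\,\frac{\psi(x^*)+s}{x^*}+4\sqrt{2KT}+2K\leq T\,G(s)+8\sqrt{KT}.\]

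\medskip\noindent
\textbf{Step 3:} We prove \eqref{equivR}.

By \eqref{size}, the last term of \eqref{lowerR} is $o(TG(s))$ as $K\to\infty$, uniformly in $T\geq K$. As $\delta$ is arbitrary, this gives the lower estimate. In the same way, the last term of \eqref{upperR} is $o(TG(s))$ uniformly in $T\geq K\sqrt{\ln K}$. For the remaining values of $T$, we have $R\leq T$ and $G(s)\geq1-e^{-\sqrt{\ln K}}$, which gives the upper estimate. \qed

\subsection{A technical lemma.}

Let $\EE_t$ denote the conditional expectation given $\ell_t$ and the play before stage $t$. Under this conditioning, $a_t$ has law $q_t$.

\begin{lemma}\label{lemest}
The estimates \eqref{estimate} are well defined, and for all $t$ and $a$:
\begin{itemize}
\item[(i)] $|\hl_t(a)|\leq1/q_t(a)$ and $\EE_t[\hl_t(a)^2]\leq2/q_t(a)$.
\item[(ii)] $\EE_t\big[\exp\big(\theta(\hl_t(a)-\ell_t(a))\big)\big]\leq1$.
\item[(iii)] $\EE_t[\langle q_t,\ell_t-\hl_t\rangle]\leq\psi(\theta K)/(\theta K)$.
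\end{itemize}
\end{lemma}

\begin{proof}
Write $q,\ell,\hl$ for $q_t(a),\ell_t(a),\hl_t(a)$. Let $x=\theta/q$, $w=w(x)$ and $c=c(x)$. We have $0<w<1<we^x=w+x$, so that $c\in(0,1)$. The argument of the logarithm in \eqref{estimate} is
\[z:=1+x(\ell-c)=w+x\ell\in[w,we^x].\]
It is positive, and $-x\leq\ln z\leq z-1\leq x(1-c)$. Hence $-1/q\leq\hl\leq c+(1-c)/q\leq1/q$ when $a_t=a$. Otherwise $\hl=c$. This proves (i).

Assertion (ii) follows from
\[\EE_t[e^{\theta\hl}]=e^{\theta c}(1-q+qz)=e^{\theta c}\big(1+\theta(\ell-c)\big)\leq e^{\theta\ell}.\]

The convex function $z\mapsto z-1-\ln z$ takes the value $\psi(x)$ at both ends of $[w,we^x]$. Therefore
\[q\,(\ell-\EE_t[\hl])=q\,\frac{z-1-\ln z}x\leq\frac{q^2}\theta\,\psi\Big(\frac\theta q\Big).\]
The right-hand side is concave in $q$ by Lemma \ref{lempsi}. Its sum over the arms is thus largest when $q_t$ is uniform, which gives (iii).
\end{proof}

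\section{The pseudo-regret}\label{secP}

In the definition of $\Rb$, the arm $k$ is chosen before the play. We may view it as a state which is known to player 1 only. We then obtain a repeated game with incomplete information and stage payoff $\ell_t(a_t)-\ell_t(k)$.

\subsection{Dynamic programming.}

Let $p\in\Delta(K)$ be a belief on the state. Let $m\in[0,1]^{K\times K}$, where $m_{k,a}$ is the probability that arm $a$ has loss $1$ rather than $0$ in state $k$. Put $\bar m_a=\sum_kp_km_{k,a}$. The posterior belief after playing $a$ is the random vector $\pi^a$ equal to
\[\Big(\frac{p_km_{k,a}}{\bar m_a}\Big)_k\ \text{ with probability }\bar m_a,\qquad\Big(\frac{p_k(1-m_{k,a})}{1-\bar m_a}\Big)_k\ \text{ with probability }1-\bar m_a.\]
For a bounded function $f$ on $\Delta(K)$, define
\[H_a(f)(p,m):=\bar m_a-\sum_kp_km_{k,k}+\EE[f(\pi^a)],\qquad\Psi(f)(p):=\sup_m\min_aH_a(f)(p,m).\]
The operator $\Psi$ is nondecreasing and commutes with the addition of constants. Let $V_0=0$ and $V_{n+1}=\Psi(V_n)$. The next statement is a version of the standard recursive formula for such games (see \cite{MSZ}). Minmax duality was applied to bandit problems in \cite{BDKP,LS}.

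\begin{proposition}\label{propDP}
$\Rb(K,T)=\sup_{p\in\Delta(K)}V_T(p)$.
\end{proposition}

\begin{proof}
Suppose that player 1 draws a state $\kappa$ at random, and uses losses in $\{0,1\}^K$ according to a strategy which may depend on $\kappa$. Let $\pi_t$ be the conditional law of $\kappa$ given $\CH_t$. Let $m^t_{k,a}=\PP(\ell_t(a)=1|\kappa=k,\CH_{t-1})$, defined arbitrarily if $\pi_{t-1}(k)=0$. Given $\CH_{t-1}$, the action $a_t$ is independent of $(\kappa,\ell_t)$. Hence $\pi_t$ is obtained from $\pi_{t-1}$ and $m^t$ by the formulas above, and
\begin{equation}\label{onestep}
\EE\big[\ell_t(a_t)-\ell_t(\kappa)+V_{T-t}(\pi_t)\,\big|\,\CH_{t-1},a_t\big]=H_{a_t}(V_{T-t})(\pi_{t-1},m^t).
\end{equation}

Fix $p$ and $\varepsilon>0$, and let player 1 draw $\kappa$ with law $p$. He observes the history of player 2, so he can compute $\pi_{t-1}$. He selects a matrix $m^t$ which is $\varepsilon$-optimal in $\Psi(V_{T-t})(\pi_{t-1})$, and draws the losses with means $(m^t_{\kappa,a})_a$. Whatever player 2 does, the right-hand side of \eqref{onestep} is at least $V_{T-t+1}(\pi_{t-1})-\varepsilon$. Summing over $t$, we get
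\[\EE\Big[\sum_t\ell_t(a_t)-L(\kappa)\Big]\geq V_T(p)-T\varepsilon.\]
The same inequality holds conditionally on $\kappa=k$ for some $k$. Thus $\Rb(K,T)\geq V_T(p)$.

Conversely, consider the finite game in which player 1 chooses a state and a pure strategy with losses in $\{0,1\}^K$. Against a given mixed strategy, player 2 can compute $\pi_{t-1}$ and $m^t$ by induction, and play an arm which minimizes the right-hand side of \eqref{onestep}. This minimum is at most $V_{T-t+1}(\pi_{t-1})$, so the expected total payoff is at most $V_T(\pi_0)$. By the minmax theorem, some strategy $\tau$ guarantees $\sup_pV_T(p)$ in this finite game.

For losses in $[0,1]^K$, let $\ell'_t(a)=\mathbf 1\{U_t\leq\ell_t(a)\}$, where the $U_t$ are independent and uniform on $[0,1]$. Player 2 applies $\tau$ to the observations $\ell'_t(a_t)$. The sequence $\ell'$ is generated by a randomized strategy of player 1 in the finite game. Replacing $\ell$ by $\ell'$ changes neither $\EE[\ell_t(a_t)]$ nor $\EE[\ell_t(k)]$, so the guarantee is the same.
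\end{proof}

\begin{remark}\label{remHJ}
A formal expansion of $\Psi$ for matrices $m$ close to $1/2$ leads to the equation
\[\partial_nV=\sum_a\ \sup_{x\in\RR^K,\ \sum_kx_k=0}\big\{x_a+2p_a\langle x,D^2_pV\,x\rangle\big\}.\]
Without the constraint on $x$, the function $\sqrt n\sum_k\sqrt{p_k}$ is a solution. This heuristic explains the functions chosen below, but it is not used in the proof.
\end{remark}

\subsection{Proof of Theorem \ref{thmP}.}

For $u,v\in[0,1]$, let $\alpha(u,v):=|\arcsin\sqrt u-\arcsin\sqrt v|$. Elementary trigonometry gives
\begin{equation}\label{angle}
\sqrt{uv}+\sqrt{(1-u)(1-v)}=\cos\alpha(u,v),\qquad|u-v|\leq\sin\alpha(u,v).
\end{equation}
The derivative of $\arcsin\sqrt u$ is $(1-4(u-\frac12)^2)^{-1/2}$. Hence, for $0\leq\beta<\frac12$,
\begin{equation}\label{angle2}
|u-\tfrac12|\leq\beta,\ \ |v-\tfrac12|\leq\beta\quad\Longrightarrow\quad1-\cos\alpha(u,v)\leq\frac{(u-v)^2}{2(1-4\beta^2)}.
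\end{equation}

\medskip\noindent
\textbf{Part 1:} We prove that $W_n(p):=\sqrt n\sum_k\sqrt{p_k}$ is a supersolution, that is $\Psi(W_n)\leq W_{n+1}$.

As in the analysis of Thompson sampling in \cite{RVR,LS}, we average over $a$ with the weights $p_a$. The potential $\sum_k\sqrt{p_k}$ is that of \cite{LS}. The improvement by a factor $\sqrt2$ comes from letting its coefficient depend on the number of remaining stages.

Fix $p$ and $m$, and let $\alpha_a=\alpha(\bar m_a,m_{a,a})$. By \eqref{angle}, $\EE[\sqrt{\pi^a_k}]=\sqrt{p_k}\cos\alpha(\bar m_a,m_{k,a})$ for all $k$. Bounding the cosine by $1$ for $k\neq a$, we get
\[\EE[W_n(\pi^a)]\leq W_n(p)-\sqrt{np_a}\,(1-\cos\alpha_a).\]
The average of the stage payoffs is $\sum_ap_a(\bar m_a-m_{a,a})\leq\sum_ap_a\sin\alpha_a$. By the Cauchy-Schwarz inequality,
\begin{align*}
\sum_ap_aH_a(W_n)(p,m)-W_n(p)&\leq\sum_ap_a\big(\sin\alpha_a+\sqrt{np_a}\cos\alpha_a-\sqrt{np_a}\big)\\
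&\leq\sum_ap_a\big(\sqrt{1+np_a}-\sqrt{np_a}\big)\\
&=\sum_{a:\,p_a>0}\frac{\sqrt{p_a}}{\sqrt{n+1/p_a}+\sqrt n}\ \leq\ W_{n+1}(p)-W_n(p).
\end{align*}
This proves the claim. By induction $V_T\leq W_T\leq\sqrt{KT}$, and Proposition \ref{propDP} gives the upper bound.

\medskip\noindent
\textbf{Part 2:} We prove that $F_n(p):=\sum_k\sqrt{np_k+9}$ is an approximate subsolution:
\begin{equation}\label{subsol}
\Psi(F_n)\geq F_{n+1}-\frac1{2\sqrt{n+9}}.
\end{equation}

We construct a matrix $m$ for which the extra loss of each arm pays for the information that this arm reveals. Fix $n\geq0$ and $p\in\Delta(K)$, and define
\[z_k:=\sqrt{np_k+9},\quad\rho_k:=\frac{np_k}{z_k^2}=1-\frac9{z_k^2},\quad S:=\sum_kp_kz_k,\quad\omega_k:=\frac{p_kz_k}S,\quad e_k:=\frac{1-\omega_k}{z_k}.\]
Let
\[m_{k,a}:=\frac12+\frac{e_a}2-b_{k,a},\qquad\text{where}\quad b_{a,a}:=e_a\quad\text{and}\quad b_{k,a}:=-\frac{p_az_k}{z_aS}\ \text{ for }k\neq a.\]
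Since $z_k$ is a nondecreasing function of $p_k$, we have $p_az_k\leq\max\{p_az_a,p_kz_k\}\leq S$. Hence $|b_{k,a}|\leq1/z_a$ for all $k$, and
\begin{equation}\label{range}
|m_{k,a}-\tfrac12|\leq\frac3{2z_a}\leq\frac12,
\end{equation}
so that $m\in[0,1]^{K\times K}$. Moreover $\sum_kp_kb_{k,a}=p_ae_a-\frac{p_a}{z_a}(1-\omega_a)=0$. Thus $\bar m_a=(1+e_a)/2$, while $m_{k,k}=(1-e_k)/2$. The stage payoff is therefore
\begin{equation}\label{stage}
\bar m_a-\sum_kp_km_{k,k}=\frac{e_a}2+\frac12\sum_kp_ke_k.
\end{equation}

We claim that, for every arm $a$,
\begin{equation}\label{drop}
F_n(p)-\EE[F_n(\pi^a)]\leq\frac{e_a}2.
\end{equation}
Put $d_k=\rho_kb_{k,a}$. The variable $n\pi^a_k+9$ is equal to $z_k^2(1-d_k/\bar m_a)$ with probability $\bar m_a$, and to $z_k^2(1+d_k/(1-\bar m_a))$ otherwise. By \eqref{angle},
\[F_n(p)-\EE[F_n(\pi^a)]=\sum_kz_k\big(1-\cos\alpha(\bar m_a,\bar m_a-d_k)\big).\]
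If $np_a=0$, all the $d_k$ vanish and \eqref{drop} holds. Assume now that $np_a>0$. The number $\bar m_a-d_k$ lies between $\bar m_a$ and $m_{k,a}$. By \eqref{range}, we may apply \eqref{angle2} with $\beta=3/(2z_a)$, for which $1-4\beta^2=\rho_a$. This gives
\[F_n(p)-\EE[F_n(\pi^a)]\leq\frac1{2\rho_a}\sum_kz_kd_k^2.\]
Using $\rho_k^2\leq\rho_k$, we have $z_ad_a^2\leq\rho_ae_a(1-\omega_a)$ and, for $k\neq a$,
\[z_kd_k^2\leq z_k\,\frac{np_k}{z_k^2}\,\frac{p_a^2z_k^2}{z_a^2S^2}=\rho_a\,\frac{\omega_a\omega_k}{z_a}.\]
The sum of these last terms over $k\neq a$ is $\rho_ae_a\omega_a$. Hence $\sum_kz_kd_k^2\leq\rho_ae_a$, which proves \eqref{drop}.

From \eqref{stage} and \eqref{drop}, we deduce that for every arm $a$,
\[H_a(F_n)(p,m)\geq F_n(p)+\sum_k\frac{p_k}{2z_k}-\sum_k\omega_k\frac{p_k}{2z_k}.\]
By concavity of the square root, the first sum is at least $F_{n+1}(p)-F_n(p)$. The function $u\mapsto u/\sqrt{nu+9}$ is increasing and $\sum_k\omega_k=1$, so the second sum is at most $1/(2\sqrt{n+9})$. This proves \eqref{subsol}.

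Since $V_0=F_0-3K$, we obtain by induction
\[V_T\geq F_T-3K-\sum_{n=0}^{T-1}\frac1{2\sqrt{n+9}}\geq F_T-3K-\sqrt T.\]
At the uniform belief, $F_T=\sqrt{KT+9K^2}\geq\sqrt{KT}$. The lower bound follows from Proposition \ref{propDP}. \qed

\appendix
\section{Technical proofs.}

\subsection{The functions $G$ and $\psi$.}

Recall that $w$, $c$ and $\psi$ are defined in \eqref{defpsi}.

\begin{lemma}\label{lemG}
The function $G$ is concave, nondecreasing and satisfies \eqref{boundsG}. For every $s>0$, there exists $x>0$ such that $\psi(x)+s\leq xG(s)$.
\end{lemma}

\begin{proof}
The maximum defining $G(s)$ is attained by lower semi-continuity, and $G(s)<1$ because $\kl(1,0)=+\infty$. Monotonicity is clear, and concavity follows from the convexity of $\kl$. The bound $G(s)\leq\sqrt{s/2}$ is Pinsker's inequality. The two lower bounds in \eqref{boundsG} follow from $\kl(1,\nu)=-\ln\nu$ and $\kl(\frac12,\frac12-\varepsilon)=-\frac12\ln(1-4\varepsilon^2)$.

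Fix $s>0$. As $G(s)<1=\sup G$, the concave function $G$ has a positive supergradient at $s$, which we write $1/x$. Whenever $\kl(\mu,\nu)$ is finite,
\[\mu-\nu\leq G(\kl(\mu,\nu))\leq G(s)+\frac{\kl(\mu,\nu)-s}x.\]
Take $\nu=c(x)$, which belongs to $(0,1)$ and satisfies $1-\nu+\nu e^x=1/w(x)$. Since $\max_\mu\{x\mu-\kl(\mu,\nu)\}=\ln(1-\nu+\nu e^x)$, we get
\[xG(s)-s\geq\max_\mu\{x(\mu-\nu)-\kl(\mu,\nu)\}=-\ln w(x)-xc(x)=\psi(x).\qedhere\]
\end{proof}

\begin{lemma}\label{lempsi}
The function $u\mapsto u^2\psi(1/u)$ is concave on $(0,+\infty)$.
\end{lemma}

\begin{proof}
We have $\psi(2y)=y\coth y-1+\ln(\sinh y/y)$, so that $\psi$ extends smoothly to $0$ with $\psi(0)=0$. The second derivative of $u^2\psi(1/u)$ is $2\psi(x)-2x\psi'(x)+x^2\psi''(x)$, where $x=1/u$. This expression vanishes at $x=0$ and its derivative in $x$ is $x^2\psi'''(x)$. It is thus enough to show that $\psi'''\leq0$ on $(0,+\infty)$. Differentiating three times,
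\[\frac{d^3}{dy^3}\,\psi(2y)=-2\,\frac{\sinh^4y+y^4(2+\cosh2y)-2y^3\sinh2y}{y^3\sinh^4y}.\]
The numerator is nonnegative, because $\sinh^4y\geq y^4+\frac23y^6$ and
\[y^4(2+\cosh2y)-2y^3\sinh2y=-y^4-\frac23y^6+\sum_{j\geq2}\frac{4^j(2j-3)}{(2j+1)!}\,y^{2j+4}.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{propO}.}

The upper bound follows from Theorem \ref{thmP}. For the lower bound, we use the change of measure argument of Garivier-M\'enard-Stoltz \cite{GMS}, with an advantage which increases over time.

Fix $\delta>0$ and a strategy $\tau$. Let $n_t=(1+\delta)T-t+1$ and $\varepsilon_t=\frac12\sqrt{K/n_t}$. Since $T/K\to\infty$, we have $\max_t\varepsilon_t\to0$. All the terms $o(1)$ below are uniform in $t$ and $\tau$. Under $\PP_0$, the losses are independent Bernoulli variables with mean $\frac12$. Under $\PP_k$, the mean of $\ell_t(k)$ is changed to $\frac12-\varepsilon_t$. Let $r_t=\frac1K\sum_k\PP_k(a_t=k)$. Averaging over $k$ and over the losses, the worst regret of $\tau$ against a fixed sequence is at least $\sum_t\varepsilon_t(1-r_t)$.

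By the chain rule, the relative entropy of the law of $(\CH_{t-1},a_t)$ under $\PP_0$ with respect to its law under $\PP_k$ is $\sum_{u<t}\PP_0(a_u=k)\,\kl(\frac12,\frac12-\varepsilon_u)$. It is at least $\kl(\PP_0(a_t=k),\PP_k(a_t=k))$. Averaging over $k$ and using convexity,
\[\kl\Big(\frac1K,r_t\Big)\leq\frac1K\sum_{u<t}\kl\big(\tfrac12,\tfrac12-\varepsilon_u\big)=(1+o(1))\sum_{u<t}\frac1{2n_u}\leq\frac12\ln\frac{n_1}{n_t}+o(1),\]
where we used that $n_1/n_t\leq1+1/\delta$. On the other hand, as $K\to\infty$,
\[\kl\Big(\frac1K,r_t\Big)\geq\Big(1-\frac1K\Big)\ln\frac1{1-r_t}-o(1).\]
Hence $1-r_t\geq(1-o(1))\sqrt{n_t/n_1}$, and
\[\sum_t\varepsilon_t(1-r_t)\geq(1-o(1))\,\frac T2\sqrt{\frac K{n_1}}=\frac{1-o(1)}{2\sqrt{1+\delta}}\,\sqrt{KT}.\]
The result follows since $\delta$ is arbitrary. \qed

\end{document}
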